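# The topology of Loewner spaces of dimension greater than two

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact metric space is *$Q$-Loewner* if it is Ahlfors $Q$-regular and satisfies a $(1,Q)$-Poincaré inequality. For every non-integer $Q>2$, we determine all topological types of $Q$-Loewner spaces. They are exactly the Peano continua of topological dimension less than $Q$ which have the disjoint arcs property. The same holds for integer $Q>2$, apart from the borderline case in which the topological dimension equals $Q$. The Loewner metric can always be chosen to have analytic dimension one.

In particular, the Menger compacta and the Pontryagin surfaces carry Loewner metrics. So does the boundary of every hyperbolic group which is connected and has no local cut points. The metrics are constructed from connected open covers of the given continuum, indexed by the vertices of a fixed sequence of Laakso graphs.

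**Contents**

1. Introduction
2. Loewner spaces of dimension greater than two have the disjoint arcs property
3. Connected covers of continua with the disjoint arcs property
4. Covers indexed by Laakso graphs via a substitution rule
5. The metric, the measure and the Poincaré inequality
6. Proofs of the main results

## 1. Introduction

This paper concerns the following question: which compact spaces are homeomorphic to Loewner spaces? Loewner spaces are the natural setting for quasiconformal analysis, and they arise whenever the boundary of a hyperbolic group attains an Ahlfors regular conformal dimension greater than one [BK2]. However, their topological types have been found one family at a time. For the Sierpiński carpet, examples of dimension less than $2$ were first published by Cheeger and Eriksson-Bique [CE].

Here we answer the question in dimensions $Q>2$; see Theorem 1.4. We begin with the definitions and the known examples. The statements of our results start in Subsection 1.4.

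### 1.1. Loewner spaces

For a Lipschitz function $f$, put
$$\operatorname{Lip}f(x)=\limsup_{x'\to x}\frac{|f(x')-f(x)|}{d(x,x')}.$$
We write $f_B$ for the mean of $f$ over $B$.

**Definition 1.1.** Let $Q>1$. A compact metric space $Y$ with more than one point is *$Q$-Loewner* if its $Q$-dimensional Hausdorff measure $\mu$ has two properties. First, $\mu(B(x,r))\asymp r^Q$ for $0<r\le\operatorname{diam}Y$. Second, there are constants $C,\tau$ such that, for every Lipschitz $f$ and every ball $B$ of radius $r$,
$$\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\le Cr\Big(\frac1{\mu(\tau B)}\int_{\tau B}(\operatorname{Lip}f)^Q\,d\mu\Big)^{1/Q}.\tag{1.2}$$

This is equivalent to the original definition of Heinonen and Koskela for Ahlfors regular spaces; see [HK], [Ke]. By a theorem of Tyson [Ty], a Loewner space realizes its conformal dimension. By a theorem of Cheeger [Ch], it has a measurable differentiable structure.

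The space has *analytic dimension one* if, for instance, there is a single Lipschitz function $h$ with the following property. For every Lipschitz $f$ and almost every $x$, there is a unique number $a$ with
$$f(x')-f(x)=a\,(h(x')-h(x))+o(d(x,x')).$$

### 1.2. Earlier examples and restrictions

Manifolds carry Loewner metrics arising from Riemannian geometry, sub-Riemannian geometry and quantitative topology [Se]. Examples of topological dimension one were given by Bourdon and Pajot [BP] and by Laakso [La]. Loewner carpets of dimension $2$ appear in [MTW], and those of every dimension $Q\in(1,2)$ appear in [CE].

The work closest to ours is that of Kleiner and Schioppa [KS]. They constructed particular spaces with a Poincaré inequality, analytic dimension one and arbitrary topological dimension. In [KS], as in [La] and [CE], the topological type is an output of the construction. Here it is prescribed.

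There are also restrictions. A Loewner space is connected and locally connected, has no local cut points [Ko], and has topological dimension at most $Q$. Moreover, Bonk and Kleiner showed that a $Q$-Loewner $2$-sphere must have $Q=2$ [BK1]. The reason is that curves on a surface are forced to cross.

### 1.3. The disjoint arcs property

A *Peano continuum* is a nonempty, compact, connected and locally connected metrizable space.

**Definition 1.3.** A Peano continuum has the *disjoint arcs property* if any two paths in it can be uniformly approximated by paths with disjoint images.

This is the property that characterizes the Menger curve among one-dimensional Peano continua [Be]. A Peano continuum has it if and only if it has no local cut points and no nonempty open subset embeds in the plane; see Anderson [An] and [MOT, §3]. We use this equivalence only for examples and for Corollary 1.7.

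### 1.4. The topological characterization

We write $\dim X$ for topological dimension.

**Theorem 1.4.** *Let $X$ be a compact metrizable space. Let $Q>2$, with $Q\ne\dim X$. The following are equivalent.*

1. *$X$ is homeomorphic to a $Q$-Loewner space.*
2. *$X$ is a Peano continuum with the disjoint arcs property, and $\dim X<Q$.*

*If these conditions hold, the Loewner metric can be chosen to have analytic dimension one.*

**Corollary 1.5.** *A compact metrizable space is homeomorphic to a $Q$-Loewner space for some $Q>2$ if and only if it is a finite-dimensional Peano continuum with the disjoint arcs property.*

No homogeneity or local contractibility is assumed. For instance, the $n$-dimensional Menger compactum, $n\ge2$, is $Q$-Loewner in a suitable metric for every $Q>n$. The same is true of every compact connected topological $n$-manifold with $n\ge3$. Pontryagin surfaces carry $Q$-Loewner metrics for every $Q>2$, whereas ordinary surfaces do so for no $Q>2$.

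**Remark 1.6.** We do not decide the borderline case $Q=\dim X$. Nor do we treat the range $Q\le2$, in which planar open subsets can occur. The inequality we prove is (1.2); we make no claim about a $(1,1)$-Poincaré inequality.

### 1.5. Boundaries of hyperbolic groups

Theorem 1.4, together with the carpets of [CE], settles the question for all boundaries of hyperbolic groups.

**Corollary 1.7.** *The boundary of an infinite hyperbolic group is homeomorphic to a Loewner space if and only if it is connected and has no local cut points.*

Thus, apart from disconnectedness and local cut points, topology does not obstruct a Loewner structure on the boundary. Our metrics need not be quasisymmetric to a given metric, and in general they cannot be. For example, the square of the standard Sierpiński carpet does not attain its conformal dimension [AE]. By Theorem 1.4, it is nevertheless homeomorphic to a $Q$-Loewner space for every $Q>2$.

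### 1.6. Laakso graphs and connected covers

We fix a sequence of graphs $\Gamma_k$ of the type used in [La] and [CK]. To each vertex of $\Gamma_k$ we assign a connected open subset of $X$, so that adjacent vertices receive intersecting sets. The edges of the graphs supply the curves needed for the Poincaré inequality.

The topology of $X$ forces further intersections, which we call *weak*. As in [KS], the resulting identifications must not create shortcuts. There are three points in the construction.

- **Weak intersections are placed in general position.** They are confined to an $(n-1)$-dimensional subset of an $n$-dimensional box. This bounds the local combinatorics and gives the threshold $Q>n$.
- **Each weak intersection produces at least two at the next level.** It therefore has positive $Q$-capacity, as in the gluing theorem of [HK, §6].
- **The sets are made to shrink to points.** Each set is a union of small connected pieces. The number of pieces is uncontrolled, but it decreases at each step, and it never enters the estimates.

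Connecting sets by thin tubes is a classical device from the theories of partitions, monotone maps and Menger compacta [Bi], [Wa], [Be]. The general position lemma is a finite version of Hurewicz's theorem on maps of bounded multiplicity. Defining a metric by chains of covering sets is also standard; compare [Ca].

### 1.7. Overview of the remainder of the paper

Section 2 proves the necessity in Theorem 1.4. Section 3 develops the topological tools. Section 4 constructs the covers, and Section 5 turns them into a Loewner metric. Section 6 deduces the results stated above.

### 1.8. Notation and conventions

We write $A\lesssim B$ if $A\le CB$, with $C$ independent of the level, location and function under consideration. We write $A\asymp B$ if also $B\lesssim A$. On $\mathbb R^n$ we use the maximum norm. A *walk* in a graph is a sequence of vertices in which consecutive terms are equal or adjacent. The *order* of a family of sets is the largest number of members with a common point.

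We use the basic theorems of dimension theory for separable metric spaces as given in [En]: the countable sum theorem, the separation theorem, and the theorems on shrinking and swelling of finite covers.

## 2. Loewner spaces of dimension greater than two have the disjoint arcs property

In this section we show that two independent random curves in such a space almost surely miss each other.

**Proposition 2.1.** *If $Y$ is $Q$-Loewner with $Q>2$, then $Y$ is a Peano continuum with the disjoint arcs property, and $\dim Y\le Q$.*

*Proof.* The space $Y$ is quasiconvex [Ch], [Ke], so it is a Peano continuum. Its topological dimension is at most its Hausdorff dimension.

Put $q=Q/(Q-1)$, so that $q<Q$. Let $x\ne y$. By [Ke, Theorem 2], the curves from $x$ to $y$ of length at most $Cd(x,y)$ have positive $Q$-modulus with respect to a finite Riesz-weighted measure. On compact subsets of $Y\setminus\{x,y\}$, this measure is bounded by a multiple of $\mu$.

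By the duality between modulus and probability measures [ADS], there is a random curve $\gamma$ in this family whose expected arclength measure has a density $w\in L^q_{\rm loc}(Y\setminus\{x,y\},\mu)$. If $B$ has radius $r$ and the closure of $2B$ misses $x$ and $y$, then
$$\theta(B):=\mathbb P(\gamma\cap B\neq\emptyset)\le\frac1r\int_{2B}w\,d\mu\lesssim\Big(\int_{2B}w^q\,d\mu\Big)^{1/q}.\tag{2.2}$$
In particular, $\gamma$ almost surely misses any given point other than its endpoints.

Let $\gamma'$ be an independent random curve of the same kind, with endpoints distinct from $x$ and $y$. Define $\theta'$ correspondingly. Let $K$ be a compact set missing all four endpoints, and cover it by $r$-balls whose doubles have bounded overlap. By (2.2), the sums $\sum\theta(B)^q$ and $\sum\theta'(B)^q$ remain bounded as $r\to0$, while $\max\theta'(B)\to0$. Since $Q>q$,
$$\mathbb P(\gamma\cap\gamma'\cap K\ne\emptyset)\le\sum\theta(B)\theta'(B)\le\Big(\sum\theta(B)^q\Big)^{1/q}\Big(\sum\theta'(B)^Q\Big)^{1/Q}\longrightarrow0.$$
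Hence $\gamma$ and $\gamma'$ are almost surely disjoint.

Given two paths, subdivide them finely and perturb the subdivision points so that they are all distinct. Join consecutive points by independent random curves as above. The resulting paths approximate the given ones and are almost surely disjoint. ∎

## 3. Connected covers of continua with the disjoint arcs property

From now until the end of Section 5, $X$ is a Peano continuum with the disjoint arcs property. A *connected cover* is a finite indexed family of nonempty connected open sets whose union is $X$. Different indices may carry the same set.

Every compact subset of a connected open set $O$ lies in a connected open set whose closure is contained in $O$. Consequently, a connected cover $\{O_i\}$ can be *shrunk* to a connected cover $\{O_i'\}$ with $\overline{O_i'}\subset O_i$. Given a finite set $S$, we can also arrange that $S\cap O_i'=S\cap O_i$.

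### 3.1. Thin continua

Call a compact set $T\subset X$ *thin* if the paths which miss $T$ are dense in $C([0,1],X)$. A finite union of thin sets is thin.

**Lemma 3.1.** *Let $O$ be a connected open set.*

1. *If $T$ is thin or finite, then $O\setminus T$ is connected and dense in $O$.*
2. *Given finitely many nonempty open subsets of $O$ and a thin set $T'$, there is a thin continuum in $O\setminus T'$ which meets each of these subsets.*

*Proof.* For thin $T$, assertion (1) follows by approximating paths in $O$, including constant ones, and using local connectedness at the endpoints.

Suppose a point $x$ separated $O$. Take a path in $O$ joining two components of $O\setminus\{x\}$. All sufficiently close approximations to it would contain $x$, contrary to the disjoint arcs property. Since $X$ has no isolated points, (1) follows for finite $T$.

The pairs of paths with disjoint images form an open dense subset of $C([0,1],X)^2$. By the Kuratowski–Ulam theorem, a generic path therefore has thin image. The paths in $O\setminus T'$ which meet all the given subsets form a nonempty open set. This proves (2). ∎

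### 3.2. Splitting and subdividing a cover

The next lemma splits one member of a cover into two connected sets. The two sets may overlap each other freely, but their intersections with the other members are controlled.

**Lemma 3.2.** *Let $O_0,\dots,O_l$ be a connected cover and let $S$ be finite. Let $A,B$ be open sets with $O_0\subset A\cup B$. There is a connected cover $O^A,O^B,O_1',\dots,O_l'$, with $O^A,O^B\subset O_0$ and $O_j'\subset O_j$, such that for all $j\ge1$,*
$$O^A\cap O_j'\subset A,\qquad O^B\cap O_j'\subset B,$$
$$S\cap O^A=S\cap O_0\cap A,\qquad S\cap O^B=S\cap O_0\cap B,\qquad S\cap O_j'=S\cap O_j.$$

*Proof.* Choose compact sets $F_j\subset O_j$ which cover $X$. Choose finitely many components of $O_0\cap A$ and of $O_0\cap B$ which cover $F_0$, including all those that meet $S$. By Lemma 3.1, some thin continuum $T\subset O_0\setminus S$ meets each of them.

Let $V^A$ be the union of all components of $O_0\cap A$ which meet $T$, and define $V^B$ likewise. The open set $V=V^A\cup V^B$ contains $F_0\cup T$.

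For $j\ge1$, the set $(F_j\setminus V)\cup(S\cap O_j)$ is a compact subset of the connected open set $O_j\setminus T$. Choose a nonempty connected open set $O_j'$ which contains it and has closure in $O_j\setminus T$.

Finally, let $N\subset O_0$ be a connected open neighborhood of $T$ which misses $S$ and all the $O_j'$. The sets $O^A=N\cup V^A$ and $O^B=N\cup V^B$ have the required properties. ∎

A *box* is a product of finite intervals of integers.

**Proposition 3.3.** *Let $\{O_i\}$ be a connected cover, $S$ a finite set, and $g:X\to\mathbb R^n$ a continuous map. Let $J_i\subset\mathbb Z^n$ be boxes such that $\operatorname{dist}(g(x),J_i)<1$ for $x\in O_i$. There is a connected cover $\{O_{i,a}:a\in J_i\}$, with $O_{i,a}\subset O_i$, satisfying the following.*

1. *If $O_{i,a}\cap O_{j,b}\ne\emptyset$, then $|a-b|\le1$.*
2. *If $x\in O_{i,a}\cap O_{j,b}$ and $i\ne j$, then $|g(x)-a|<1$.*
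3. *If $x\in S\cap O_i$, $a\in J_i$ and $|g(x)-a|<1$, then $x\in O_{i,a}$.*

*Proof.* We may treat the coordinates successively, so it suffices to consider $n=1$.

We split off the elements of each $J_i$ one at a time, in increasing order. At an intermediate stage, $J_i$ is partitioned into singletons followed by a terminal interval. We call these its *blocks*. We maintain a connected cover by sets $O_{i,I}\subset O_i$, one for each block $I$, with the following properties.

- (a) For fixed $i$, the sets belonging to nonconsecutive blocks are disjoint.
- (b) If $x\in O_{i,I}$ lies in $S$, or in some $O_{j,I'}$ with $j\ne i$, then $\operatorname{dist}(g(x),I)<1$.
- (c) If $x\in S\cap O_i$ and $\operatorname{dist}(g(x),I)<1$, then $x\in O_{i,I}$.

These hold initially, when each $J_i$ is a single block.

Suppose that the terminal block of $J_i$ is $I=\{a\}\cup I^+$, where $a=\min I$ and $I^+\ne\emptyset$. After shrinking, we may assume that (a) and (b) hold for the closures. Let $E$ be the union of $S$ and the closures of all sets whose first index is not $i$. Let $P$ be the closure of $O_{i,\{a-1\}}$, or the empty set if there is no such block. Put
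$$A=X\setminus\big(E\cap\{g\ge a+1\}\big),\qquad B=X\setminus\Big(P\cup\big(E\cap\{g\le a\}\big)\Big).$$
By (b), we have $g<a$ on $P\cap E$. Hence $A\cup B=X$.

Apply Lemma 3.2 to $O_{i,I}$. Assign $O^A$ to $\{a\}$ and $O^B$ to $I^+$. Since $B$ misses $P$, property (a) persists. On $E$ we have $g<a+1$ in $A$ and $g>a$ in $B$, so (b) persists. A point of $S$ with $g<a+1$ lies in $A$. A point of $S$ with $g>a$ is not in $P$, and so lies in $B$. Thus (c) persists.

When all blocks are singletons, (a)–(c) give (1)–(3). ∎

### 3.3. Covers with low-dimensional overlaps

**Proposition 3.4.** *Suppose $\dim X\le n$, where $n\ge2$. Let $\{O_i\}$ be a connected cover. There are continua $K_i\subset O_i$ which cover $X$ and satisfy the following.*

1. *The family $\{K_i\}$ has order at most $n+2$.*
2. *$\dim(K_i\cap K_j)\le n-1$ for $i\ne j$.*
3. *Whenever $O_i\cap O_j\neq\emptyset$, with $i=j$ allowed, some point $x_{ij}\in K_i\cap K_j$ lies in no other $K_l$.*

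*Proof.* Choose distinct points $x_{ij}\in O_i\cap O_j$, one for each unordered pair as in (3). Delete $x_{ij}$ from every $O_l$ with $l\notin\{i,j\}$. By Lemma 3.1, we still have a connected cover.

Take an open cover $\{V_i\}$ of order at most $n+1$, with $\overline{V_i}\subset O_i$. Add a small neighborhood of $x_{ij}$ to both $V_i$ and $V_j$. This preserves the bound on the order. By compactness, we may discard all but finitely many components of each $V_i$, keeping a cover and keeping the points $x_{ij}$.

By Lemma 3.1, there are pairwise disjoint continua $T_i\subset O_i$ such that $T_i$ meets every component of $V_i$. Add to the $V_i$ pairwise disjoint connected open neighborhoods of the $T_i$, contained in the respective $O_i$. We obtain a connected cover $\{O_i^+\}$ of order at most $n+2$.

Next, choose an open cover $\{W_i\}$ with $\overline{W_i}\subset O_i^+$ and $\dim\partial W_i\le n-1$. Order the indices. Let $F_i$ consist of $\overline{W_i}\setminus\bigcup_{j<i}W_j$ together with the points $x_{ij}$. These compact sets cover $X$. Their pairwise intersections have dimension at most $n-1$.

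Map the Cantor set continuously onto $F_i$. Extend this map to a path in $O_i^+$ by filling each complementary interval with an arc or a point, with diameters tending to zero. This is possible because $O_i^+$ is connected and locally arcwise connected. Let $K_i$ be the image of the path. It is the union of $F_i$ and countably many arcs. Since $n-1\ge1$, the countable sum theorem gives (2). Assertions (1) and (3) follow from $K_i\subset O_i^+$. ∎

## 4. Covers indexed by Laakso graphs via a substitution rule

Fix an integer $n\ge2$ and a number $Q$ with $\dim X\le n<Q$. In this section we construct the covers. Their properties are collected in Proposition 4.2.

### 4.1. General position and the choice of constants

**Lemma 4.1.** *Let $P\subset\mathbb R^n$ be finite, with all coordinates of all its points algebraically independent over $\mathbb Q$. For $p\in P$, let $A_p$ be the set of convex combinations of at most $n$ points of $P$ in which $p$ has weight at least $1/n$. There is $\varepsilon>0$ such that every closed ball of radius $\varepsilon$ meets at most $n^2$ of the sets $A_p$.*

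*Proof.* The sets $A_p$ are compact. It therefore suffices to show that no point $y$ lies in more than $n^2$ of them.

Otherwise, we can choose representations of $y$ with supports $S_1,\dots,S_{n+1}$, each of size at most $n$, such that $S_r$ contains a point $p_r$ of positive weight which lies in no earlier support. Put
$$L_r=\operatorname{aff}S_1\cap\dots\cap\operatorname{aff}S_r.$$
Then $y\in L_r$ and $\dim L_1\le n-1$. We obtain a contradiction by showing that $L_r\ne L_{r-1}$ for $r\ge2$.

Suppose that $L_{r-1}\subset\operatorname{aff}S_r$, and put $S'=S_r\setminus\{p_r\}$. Since $S_r$ is affinely independent, $y\notin\operatorname{aff}S'$. Both $L_{r-1}$ and $\operatorname{aff}S'$ are defined over the field $\mathbb F$ generated by the coordinates of $P\setminus\{p_r\}$. Hence $L_{r-1}\setminus\operatorname{aff}S'$ contains a point $y'\in\mathbb F^n$.

It follows that $p_r\in\operatorname{aff}(S'\cup\{y'\})$. This is a proper affine subspace defined over $\mathbb F$, which contradicts algebraic independence. ∎

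We now choose the constants, in the following order. Put
$$R=8n^2+5,\qquad \Delta=16\cdot3^n\big(5+n^2(n+2)\big).$$

Fix a finite set of *colors*, each of which is assigned a residue modulo $3$. We take more than $(n+2)(\Delta+1)^{2R}2^\Delta$ colors of each residue. For every color $\gamma$, choose $p_\gamma\in(1/4,3/4)^n$, with all coordinates algebraically independent.

For $j\in\mathbb Z$, let $P_j$ consist of the points $p_\gamma+(t,0,\dots,0)$, where $t\in\{j,j+1,j+2\}$ has the residue of $\gamma$. Up to translation, there are only three such sets. Choose $\varepsilon\in(0,1/4)$ which satisfies Lemma 4.1 for all of them. So far, everything depends only on $n$.

Finally, choose an integer $m\ge100/\varepsilon$ and put $M=\lceil100(R+1)m/\varepsilon\rceil$. Since $Q>n$, we can take $m$ so large that
$$4(M+1)^{n-1}\le m^{Q-1}.$$

### 4.2. The Laakso graphs

For $k\ge1$, put
$$Y_k=\{0,\dots,M\}^{n-2}\times\{0,\dots,M_k\},\qquad\Lambda_k=Y_k\times\{1,2,3,4\}.$$
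We choose the bounded sequence $M_k\ge M$ so that
$$|\Lambda_1|\cdots|\Lambda_k|\asymp m^{k(Q-1)}.$$
To do this, let $b=m^{Q-1}/\big(4(M+1)^{n-2}\big)$. Take $M_k+1=\lfloor b\rfloor$ if the preceding product exceeds $m^{(k-1)(Q-1)}$, and $M_k+1=\lfloor b\rfloor+1$ otherwise.

Enumerate $Y_k$ as $y_1,y_2,\dots$ so that consecutive points have distance $1$. The second component of a letter $(y,u)\in\Lambda_k$ is called its *row*.

Let $\Gamma_0=[0,1]$, regarded as a single edge. To obtain $\Gamma_{k+1}$, subdivide each edge of $\Gamma_k$ into $m$ equal parts and take the product of the subdivided graph with $\Lambda_{k+1}$. Number the subdivision points of each old edge by $s=0,\dots,m$, in increasing order. Over these points, make the following identifications, called *wormholes*.

- At $s=3$, identify $(y,2)$ with $(y,3)$, for every $y$.
- At $s=6$, identify $(y,3)$ with $(y,4)$.
- At $s=m-3$, identify $(y,1)$ with $(y,2)$.
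- At $s=9$, identify $(y_j,u)$ with $(y_{j+1},u)$, for odd $j$ and every $u$.
- At $s=12$, do the same for even $j$.

Thus $\Gamma_k$ is a quotient of $[0,1]\times\Lambda_1\times\dots\times\Lambda_k$. We call the first coordinate *time* and denote it by $h$. There is a natural projection $\pi:\Gamma_{k+1}\to\Gamma_k$. We will use three immediate facts.

- **(G1)** A vertex has at most two edges in each time direction.
- **(G2)** The edges of $\Gamma_{k+1}$ lying over a given edge of $\Gamma_k$ form a connected graph of bounded size.
- **(G3)** The times at which $\Gamma_k$ branches are at least $3m^{-k}$ apart. Hence every component of the subgraph spanned by three consecutive vertex times has combinatorial diameter at most $4$.

A vertex $z$ of $\Gamma_{k+1}$ has a *position*
$$a(z)=\big(m^{k+1}h(z),\,y(z)\big)\in\mathbb Z^n,$$
where $y(z)$ comes from its last letter. At the wormholes with $s=9,12$ there are two possible positions, at distance $1$. We fix one of them.

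### 4.3. The covers

Suppose that $\{U_v\}$ is a connected cover indexed by the vertices of $\Gamma_k$. Its *contact graph* $G_k$ joins distinct vertices whose sets intersect. An edge of $G_k$ is *weak* if it is not an edge of $\Gamma_k$.

**Proposition 4.2.** *There are connected covers $\{U_v\}$, indexed by the vertices of $\Gamma_k$ for $k\ge0$, with the following properties. Each vertex $z$ of $\Gamma_{k+1}$ has a parent $p(z)$, which is a vertex of $\Gamma_k$.*

1. *$\overline{U_z}\subset U_{p(z)}$. If $\pi(z)$ is a vertex, then $p(z)=\pi(z)$. Otherwise, $p(z)$ is an endpoint of the edge containing $\pi(z)$.*
2. *$\Gamma_k\subset G_k$, and adjacent vertices of $G_k$ have times differing by at most $m^{-k}$.*
3. *$G_k$ has degree at most $\Delta$.*
4. *For each weak edge $vv'$ of $G_k$, there are two distinct weak edges $zz'$ of $G_{k+1}$ with $p(z)=v$ and $p(z')=v'$.*
5. *Let $z_0,\dots,z_l$ be a walk in $G_{k+1}$ such that, for all $j$,*
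$$|h(z_j)-h(z_0)|\le10m^{-k-1},\qquad \operatorname{dist}_{G_{k+1}}(z_j,z_0)\le(R+1)m.$$
*Then $\operatorname{dist}_{G_k}(p(z_0),p(z_l))<R$.*
6. *If $|y(z)|\le1$ and $zz'$ is an edge of $G_{k+1}$, then $p(z)$ and $p(z')$ are equal or adjacent in $\Gamma_k$.*
7. *The mesh of the covers tends to zero, in any metric inducing the topology of $X$.*

*Proof.* We proceed by induction on $k$. Each $U_v$ will be given as the union of finitely many nonempty connected open *pieces*, whose intersection graph is connected. Pieces are indexed, and each index belongs to exactly one vertex. At level $0$, both vertices have the single piece $X$.

Suppose that level $k$ has been constructed, and write $t_v=m^kh(v)\in\mathbb Z$.

**Step 1. Patches.** Apply Proposition 3.4 to the family $\{O_i\}$ of all pieces. Let $K_v$ be the union of the continua $K_i$ belonging to $v$. The compact set
$$Z=\bigcup_{v\ne v'}K_v\cap K_{v'}$$
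has dimension at most $n-1$.

A *patch* is a set of vertices of the form $\sigma=\{v:x\in K_v\}$, where $x\in Z$. It is a clique in $G_k$ with at most $n+2$ vertices. The open sets $X\setminus\bigcup_{v\notin\sigma}K_v$ cover $Z$. Since $\dim Z\le n-1$, there are open sets $V_\sigma\subset X$ which cover $Z$, have order at most $n$, and satisfy $\overline{V_\sigma}\cap K_v=\emptyset$ for $v\notin\sigma$.

Replace each $O_i$ by a small connected open neighborhood of $K_i$, with closure in the old piece. Let $Z^+$ be the compact set of points which lie in the closures of pieces of two different vertices. If the neighborhoods are small enough, the following hold.

- $Z^+\subset\bigcup_\sigma V_\sigma$.
- $V_\sigma$ misses the closures of all pieces of vertices outside $\sigma$.
- Each $x_{ij}$ has a neighborhood in $O_i\cap O_j$ which meets no other piece.

The same pairs of pieces intersect as before.

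**Step 2. Placing the overlaps in general position.** By (2), for each patch $\sigma$ we can choose an integer $t_\sigma\in[0,m^k-1]$ such that $t_v\in\{t_\sigma,t_\sigma+1\}$ for all $v\in\sigma$.

Give $\sigma$ a color $\gamma(\sigma)$ whose residue is that of $t_\sigma$. We require distinct patches to have distinct colors whenever they contain vertices at $G_k$-distance at most $2R$. By (3), there are enough colors to do this greedily. Put
$$p_\sigma=p_{\gamma(\sigma)}+(t_\sigma,0,\dots,0).$$

Let $\{\psi_\sigma\}$ be a partition of unity on $Z^+$ subordinate to $\{V_\sigma\}$, and define
$$\Phi=\sum_\sigma\psi_\sigma p_\sigma\quad\text{on }Z^+.$$
If $x\in Z^+$ lies in the closure of a piece of $v$, then every patch with $\psi_\sigma(x)>0$ contains $v$. Therefore $\Phi(x)$ belongs to the convex set
$$C_v=\Big([t_v-\tfrac34,\,t_v+\tfrac34]\cap[\tfrac14,\,m^k-\tfrac14]\Big)\times[0,1]^{n-1}.$$
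By Tietze's theorem, extend $\Phi$ over the union of the closed pieces of $v$, with values in $C_v$. These unions overlap only in $Z^+$. We thus obtain a continuous map $\Phi=(\Phi_0,\Phi'):X\to\mathbb R\times\mathbb R^{n-1}$.

*Claim.* For every closed ball $\Omega\subset\mathbb R^n$ of radius $\varepsilon$, there is a set $\Sigma(\Omega)$ of at most $n^2$ colors with the following property. If $x\in Z^+$ and $\Phi(x)\in\Omega$, then some patch with color in $\Sigma(\Omega)$ contains every vertex which has a piece containing $x$.

To see this, let $\tau$ be the first coordinate of the center of $\Omega$, and let $x$ lie in a piece of $v$. Then $|t_v-\tau|<1$. The patches with $\psi_\sigma(x)>0$ all contain $v$. Hence they have distinct colors and satisfy $t_\sigma\in(\tau-2,\tau+1)$. Their points $p_\sigma$ therefore lie in one set $P_j$, with $j$ depending only on $\tau$. There are at most $n$ such patches, so one has weight at least $1/n$. The claim now follows from Lemma 4.1.

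**Step 3. The substitution rule.** If a vertex has at least two pieces, partition them into two nonempty *halves*, each with connected intersection graph. For instance, delete an edge from a spanning tree. If there is just one piece, let both halves consist of that piece.

Call two halves *linked* if a piece of one meets a piece of the other. The two halves of a vertex are linked.

Consider an edge of $\Gamma_k$ from $v$ to $v'$, where $h(v)<h(v')$. Name the halves of $v$ as $A,B$ and those of $v'$ as $C,D$, so that $B$ is linked to $C$. This is possible by (2). Assign a half to each vertex of $\Gamma_{k+1}$ over the interior of this edge by the following table, independently of $y$.

| subdivision point | row 1 | row 2 | row 3 | row 4 |
|---|---|---|---|---|
| $1\le s\le6$ | $A$ | $B$ | $B$ | $B$ |
| $s=7$ | $A$ | $B$ | $C$ | $C$ |
| $8\le s\le m-5$ | $A$ | $B$ | $C$ | $D$ |
| $s=m-4$ | $B$ | $B$ | $C$ | $D$ |
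| $m-3\le s\le m-1$ | $C$ | $C$ | $C$ | $D$ |

Over a vertex of $\Gamma_k$, assign one of its halves to rows $1,2$ and the other to rows $3,4$.

Entries identified by a wormhole receive the same half. Hence every vertex $z$ of $\Gamma_{k+1}$ has a well-defined half $H(z)$. Let $p(z)$ be the vertex to which this half belongs. Along each row, consecutive halves are equal or linked.

For a piece $i$ of $v$, let $I_i$ be the set of integers $m^{k+1}h(z)$ for which $i\in H(z)$. By the table, $I_i$ is an interval. It contains every integer in $[0,m^{k+1}]$ within distance $m-8$ of $mt_v$. Put $J_i=I_i\times Y_{k+1}$.

**Step 4. Subdividing the pieces.** Define
$$g=(m\Phi_0+\eta,\;M\Phi'),$$
where $\eta\in(0,1)$ is chosen so that the first coordinate is not an integer at any of the points $x_{ij}$. Since $m-8\ge\frac34m+2$, the image $g(O_i)$ lies in the convex hull of $J_i$.

Call a pair of intersecting pieces $i,j$ *strong* if their vertices are equal or adjacent in $\Gamma_k$. We allow $i=j$.

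For each strong pair and each $a\in J_i$, $b\in J_j$ with $|a-b|\le1$, choose a separate point close to $x_{ij}$. In a tiny neighborhood of this point, modify $g$ by convex interpolation so that its value at the point is $(a+b)/2$. Take these neighborhoods to be disjoint, contained in $O_i\cap O_j$, and disjoint from all other pieces. The condition $\operatorname{dist}(g(x),J_i)<1$ for $x\in O_i$ is preserved.

Let $S$ consist of these new points and the points $x_{ij}$ for pairs which are not strong. Apply Proposition 3.3. Its conclusion (3) gives
$$O_{i,a}\cap O_{j,b}\ne\emptyset\quad\text{if }i,j\text{ is a strong pair, }a\in J_i,\ b\in J_j,\ |a-b|\le1.\tag{4.3}$$

We now define the pieces of a vertex $z$ of $\Gamma_{k+1}$ to be
$$O_{i,a(z)},\qquad i\in H(z).$$
If $z$ has two possible positions $a,a'$, we use $O_{i,a}\cup O_{i,a'}$ instead. This union is connected by (4.3). Let $U_z$ be the union of the pieces of $z$.

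By (4.3), the intersection graph of these pieces is connected. Every $O_{i,a}$ is used by some vertex, by the definition of $I_i$. Thus $\{U_z\}$ is a connected cover.

**Step 5. Properties (1)–(4) and (6).** Property (1) holds by construction. Consecutive halves along a row are equal or linked, so (4.3) gives $\Gamma_{k+1}\subset G_{k+1}$. Proposition 3.3(1) gives the assertion about times in (2). It also shows that
$$|a(z)-a(z')|\le3\quad\text{for every edge }zz'\text{ of }G_{k+1}.\tag{4.4}$$

Suppose that $zz'$ is an edge of $G_{k+1}$ and that $p(z)p(z')$ is a weak edge. Any point $x\in U_z\cap U_{z'}$ lies in $Z^+$ and outside the neighborhoods where $g$ was modified. Proposition 3.3(2) therefore gives
$$\big|(m\Phi_0(x)+\eta,\;M\Phi'(x))-a(z)\big|\le2.\tag{4.5}$$
On $Z^+$, all coordinates of $M\Phi'$ are at least $M/4>3$. This proves (6).

To prove (3), fix $z$. By (4.5), all the values $\Phi(x)$ just considered lie in one ball of radius $\varepsilon$. The patches containing $p(z)$ have distinct colors. By the claim, there are at most $n^2(n+2)$ possible parents $p(z')$ joined to $p(z)$ by a weak edge. There are at most five other possible parents.

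The sets $O_{j,b}$ which meet $U_z$ have at most $2\cdot3^n$ possible positions $b$. By (G1), a parent and a position are used by at most eight vertices. Multiplying these bounds gives the degree bound $\Delta$.

For (4), choose intersecting pieces $i,j$ of $v,v'$. The first coordinate of $g(x_{ij})$ is not an integer. Hence there are two positions $a\in J_i\cap J_j$, with different first coordinates, for which $|g(x_{ij})-a|<1$. For each of them, $x_{ij}\in O_{i,a}\cap O_{j,a}$. We obtain two distinct edges of $G_{k+1}$ with parents $v,v'$. They are weak, because adjacent vertices of $\Gamma_{k+1}$ have parents which are equal or adjacent in $\Gamma_k$.

**Step 6. Property (5).** Consider a walk as in (5), and put $v_j=p(z_j)$. Then $v_0,\dots,v_l$ is a walk in $G_k$.

By (4.4), $|y(z_j)-y(z_0)|\le3(R+1)m$. Together with (4.5), the bound on times, and our choice of $m$ and $M$, this shows that the values $\Phi(x)$ at all weak steps $v_jv_{j+1}$ lie in one ball $\Omega$ of radius $\varepsilon$. By the claim, each weak step is contained in a patch with color in $\Sigma(\Omega)$.

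The integers $t_{v_j}$ take at most three consecutive values. By (G3), a run of steps containing no weak step has diameter at most $4$.

Suppose that the walk reaches distance $R$ from $v_0$. For each $r=0,\dots,n^2$, it has a subwalk passing from distance $8r$ to distance $8r+5$ and staying between these values. This subwalk contains a weak step, which gives a patch $\sigma_r$ with color in $\Sigma(\Omega)$.

Since patches are cliques, the $\sigma_r$ are distinct. Each contains a vertex within distance $R$ of $v_0$, so their colors are distinct. This gives $n^2+1$ colors in $\Sigma(\Omega)$, a contradiction.

**Step 7. Property (7).** Every piece at level $k+1$ is contained in a piece at level $k$. Moreover, each vertex at level $k+1$ has as many pieces as a half of its parent. Hence the maximal number of pieces of a vertex strictly decreases until it equals one.

Fix a metric on $X$. Whenever a level $k$ is reached at which every vertex has one piece, make the following adjustment before continuing. Shrink $\{U_v\}$ to $\{U_v'\}$, retaining a point in every nonempty pairwise intersection. Cover $\overline{U_v'}$ by finitely many connected open subsets of $U_v$, each meeting $\overline{U_v'}$ and having diameter less than $1/(k+1)$. Use these as the pieces of $v$, and replace $U_v$ by their union.

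Their intersection graph is connected. The contact graph and the preceding properties are unchanged. After finitely many further steps, every vertex again has one piece, and the mesh is less than $1/(k+1)$. This proves (7). ∎

## 5. The metric, the measure and the Poincaré inequality

In this section we use only the graphs $\Gamma_k$ and the conclusions of Proposition 4.2. Constants may now depend on $m$ and $Q$. Iterated parents are called *ancestors*, and each vertex counts as its own ancestor.

### 5.1. The metric

A *chain* is a finite sequence of vertices, of arbitrary levels, such that consecutive sets $U_v$ intersect. A vertex of level $k$ has *cost* $m^{-k}$. The cost of a chain is the sum of the costs of its terms. Define $d(x,x')$ to be the infimum of the costs of chains whose first set contains $x$ and whose last set contains $x'$. Then $d$ is a pseudometric, and
$$\operatorname{diam}_dU_v\le m^{-k}\quad\text{if }v\text{ has level }k.\tag{5.1}$$

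The time of a vertex differs from that of its level $k$ ancestor by at most $2m^{-k}$. Consider two consecutive terms of a chain, and let $k$ be the smaller of their levels. By Proposition 4.2(2), their times differ by at most $3m^{-k}$. It follows that
$$\text{the total variation of }h\text{ along a chain is at most six times its cost.}\tag{5.2}$$

**Lemma 5.3.** *Suppose that all terms of a chain have level at least $k$. If the level $k$ ancestors of its first and last terms have $G_k$-distance at least $R$, then its cost is at least $m^{-k-1}$.*

*Proof.* We use induction on the difference between the largest level in the chain and $k$. The conclusion is immediate if some term has level at most $k+1$.

Suppose that the cost is less than $m^{-k-1}$. The level $k+1$ ancestors form a walk $z_0,\dots,z_l$ in $G_{k+1}$. By (5.2), their times differ by at most $10m^{-k-1}$. Proposition 4.2(5) implies that this walk reaches distance greater than $(R+1)m$ from $z_0$.

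For $r=0,\dots,m-1$, take the subchain from the first arrival at distance $r(R+1)$ to the first arrival at distance $r(R+1)+R$. These subchains have disjoint index sets. By induction, each costs at least $m^{-k-2}$. Their total cost is at least $m^{-k-1}$, a contradiction. ∎

Consequently, for vertices $v,v'$ of level $k$,
$$x\in U_v,\quad x'\in U_{v'},\quad d(x,x')<m^{-k-1}\quad\Longrightarrow\quad\operatorname{dist}_{G_k}(v,v')\le R+1.\tag{5.4}$$
Together with Proposition 4.2(7), this shows that $d$ is a metric. The sets $U_v$ are open, so (5.1) shows that the identity map from $X$ to $(X,d)$ is continuous. By compactness, it is a homeomorphism.

### 5.2. The measure

Let
$$L=[0,1]\times\prod_{k\ge1}\Lambda_k.$$
Give $L$ the product $\lambda$ of Lebesgue measure and the uniform probability measures on the $\Lambda_k$.

An edge $e$ of $\Gamma_k$ consists of a time interval and a word of length $k$. Let $E(e)\subset L$ be the product of this interval with the corresponding cylinder. Then
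$$\lambda(E(e))\asymp m^{-kQ}.\tag{5.5}$$

Let $U_e$ be the union of the sets assigned to the endpoints of $e$. Its diameter is at most $2m^{-k}$. If $e'$ is an edge of $\Gamma_{k+1}$ over $e$, then $\overline{U_{e'}}\subset U_e$.

For $(t,\omega)\in L$, choose edges $e_k$ with $(t,\omega)\in E(e_k)$ and $e_{k+1}$ over $e_k$. Define $\rho(t,\omega)$ to be the unique point of $\bigcap_kU_{e_k}$. If two edges meet, their sets intersect. This gives the following facts.

- The map $\rho:L\to X$ is well defined and continuous, and $\rho(E(e))\subset U_e$. Its image is dense and compact, so it is surjective.
- Each curve $t\mapsto\rho(t,\omega)$ is $4m$-Lipschitz.
- Two points of $L$ which represent the same point of $\Gamma_k$ for all large $k$ have the same image.

Moreover, (5.2) gives $|t-t'|\le6\,d(\rho(t,\omega),\rho(t',\omega'))$. Hence time descends to a Lipschitz function $h:X\to[0,1]$.

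Put $\mu=\rho_*\lambda$.

**Lemma 5.6.** *The measure $\mu$ is Ahlfors $Q$-regular.*

*Proof.* Let $m^{-k-2}<r\le m^{-k-1}$, and put $B=B(x,r)$. By (5.4) and the degree bound, only boundedly many edges $e$ of level $k$ satisfy $U_e\cap B\ne\emptyset$. Their sets $E(e)$ cover $\rho^{-1}(B)$.

On the other hand, $B$ contains $U_{e'}$ for an edge $e'$ of level $k+3$ with $x\in U_{e'}$. Both bounds now follow from (5.5). Larger radii affect only the constants. ∎

### 5.3. The Poincaré inequality

**Proposition 5.7.** *Let $f$ be Lipschitz on $(X,d)$, and put $F=f\circ\rho$. There is a constant $\tau$, independent of $f$, such that for every ball $B$,*
$$\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\lesssim\Big(\int_{\rho^{-1}(\tau B)}|\partial_tF|^Q\,d\lambda\Big)^{1/Q}.\tag{5.8}$$

*Proof.* For an edge $e$ of level $k$, let $f_e$ and $D_e$ be the means over $E(e)$ of $F$ and $|\partial_tF|$, respectively.

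For a vertex $v$, let $f_v$ be the mean of $F(h(v),\cdot)$ over the cylinder of a word representing $v$. This does not depend on the word, because $\rho$ respects the wormholes. Put
$$N_v=\Big(\sum_{e\ni v}\int_{E(e)}|\partial_tF|^Q\,d\lambda\Big)^{1/Q}.$$

**Step 1. Estimates along the Laakso graphs.** Integration in $t$, followed by Hölder's inequality and (5.5), gives
$$|f_e-f_v|\le m^{-k}D_e\lesssim N_v\qquad(v\in e).\tag{5.9}$$

The number $f_e$ is the average of the numbers $f_{e'}$ for the level $k+1$ edges $e'$ over $e$. By (G2) and (5.9), each such edge satisfies
$$|f_{e'}-f_e|\lesssim m^{-k}D_e.$$
In particular,
$$|f_z-f_{p(z)}|\lesssim N_{p(z)}.\tag{5.10}$$
Telescoping over all subsequent levels and integrating, we also obtain
$$\frac1{\lambda(E(e))}\int_{E(e)}|F-f_e|\,d\lambda\lesssim\sum_{j\ge0}m^{-k-j}D_e\lesssim m^{-k}D_e.\tag{5.11}$$

**Step 2. Estimates across weak edges.** Let $vv'$ be a weak edge of $G_k$. Repeated use of Proposition 4.2(4) gives sets $\mathcal E_j$ of $2^j$ ordered pairs $(z,z')$ at level $k+j$. Each pair is a weak edge, and each pair in $\mathcal E_j$ has two children in $\mathcal E_{j+1}$. The pairs are distinct, since a pair determines its parents.

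Apply (5.10), average over the two children, and iterate. The remainder tends to zero because $f$ is Lipschitz. Thus
$$|f_v-f_{v'}|\lesssim\sum_{j\ge0}2^{-j}\sum_{(z,z')\in\mathcal E_j}(N_z+N_{z'}).$$

Each vertex occurs in at most $2\Delta$ pairs of $\mathcal E_j$. All the sets $U_e$ involved lie in a ball $B'$ of radius $Cm^{-k}$ centered in $U_v$. By Hölder's inequality,
$$|f_v-f_{v'}|\lesssim\sum_{j\ge0}2^{-j/Q}\Big(\int_{\rho^{-1}(B')}|\partial_tF|^Q\,d\lambda\Big)^{1/Q}\lesssim\Big(\int_{\rho^{-1}(B')}|\partial_tF|^Q\,d\lambda\Big)^{1/Q}.\tag{5.12}$$
By (5.9), the same final bound holds for edges of $\Gamma_k$.

**Step 3. Balls.** Let $B=B(x,r)$. Choose $k$ with $m^{-k-2}<r\le m^{-k-1}$, or take $k=0$ if $r>1/m$. Choose a level $k$ vertex $v_0$ with $x\in U_{v_0}$.

By (5.4), the set $\rho^{-1}(B)$ is covered by boundedly many sets $E(e)$ whose endpoints lie within $G_k$-distance $R+2$ of $v_0$. For $k=0$, this is trivially true.

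Combining (5.9), (5.11) and (5.12), we bound the mean of $|F-f_{v_0}|$ on each such $E(e)$ by a constant times the right side of (5.8). Since $\lambda(E(e))\asymp\mu(B)$, the proposition follows. ∎

We have $|\partial_tF|\le4m\,(\operatorname{Lip}f)\circ\rho$ almost everywhere. Hence (5.8) and Lemma 5.6 imply (1.2) for $\mu$. An Ahlfors $Q$-regular measure is comparable to $Q$-dimensional Hausdorff measure. Therefore $(X,d)$ is $Q$-Loewner.

### 5.4. Analytic dimension

**Proposition 5.13.** *The space $(X,d)$ has analytic dimension one, with chart function $h$.*

*Proof.* For almost every $(t,\omega)$, the number $t$ is not $m$-adic and infinitely many letters of $\omega$ have $y=0$. We claim that such a point is the only preimage of its image under $\rho$.

Suppose that $\rho(t',\omega')=\rho(t,\omega)$. Then $t'=t$. Whenever $\omega_{k+1}$ has $y=0$, Proposition 4.2(6) shows that the two points of $\Gamma_k$ determined by $(t,\omega)$ and $(t,\omega')$ are joined by a path using at most three edges.

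Fix $j$. For large $k$, such a path passes through no time in $m^{-j}\mathbb Z$. It therefore leaves the first $j$ letters unchanged. Hence $\omega'=\omega$, which proves the claim.

Now let $f$ be Lipschitz. By the claim, there is a bounded measurable function $\varphi$ on $X$ with $\partial_t(f\circ\rho)=\varphi\circ\rho$ almost everywhere. At a Lebesgue point $x$ of $\varphi$, apply (5.8) to $u=f-\varphi(x)h$. The mean oscillation of $u$ on $B(x,r)$ is then $o(r)$. Since $u$ is Lipschitz and $\mu$ is Ahlfors regular, it follows that
$$|u(x')-u(x)|=o(d(x,x')).$$
The coefficient $\varphi(x)$ is unique, because the curves $t\mapsto\rho(t,\omega)$ give $\operatorname{Lip}h\ge1/(4m)$ everywhere. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.4.* Proposition 2.1 shows that (1) implies (2). Conversely, assume (2) and put $n=\max(2,\dim X)$. Then $n<Q$. Sections 4 and 5 give a $Q$-Loewner metric of analytic dimension one which induces the topology of $X$. ∎

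*Proof of Corollary 1.5.* Necessity is Proposition 2.1. For sufficiency, apply Theorem 1.4 with any $Q>\max(2,\dim X)$. ∎

*Proof of Corollary 1.7.* Loewner spaces are connected and have no local cut points [Ko]. Conversely, suppose that the boundary $X$ of an infinite hyperbolic group has these properties. It is finite-dimensional and locally connected [BM], [Sw].

If $X$ embeds in $S^2$ with nonempty interior, then minimality of the boundary action makes it a closed surface. Hence $X=S^2$, which is $2$-Loewner. If it embeds with empty interior, it is a Sierpiński carpet by Whyburn's theorem [Wh]. It is then homeomorphic to a Loewner space by [CE].

Suppose finally that $X$ does not embed in $S^2$. We argue as in [KK]. By Claytor's theorem [Cl], $X$ contains a topological copy of $K_5$ or $K_{3,3}$. This is a proper closed subset, so a power of a suitable loxodromic element moves it into any prescribed nonempty open set. Thus no nonempty open subset of $X$ is planar. By the equivalence recalled in Subsection 1.3, $X$ has the disjoint arcs property. Corollary 1.5 applies. ∎
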